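\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb C}
\newcommand{\Rm}{\mathsf R}
\newcommand{\ev}[1]{\langle #1\rangle}

\title[Global minimizers of the $L^p$ norm of curvature]{Even-dimensional space forms are the global minimizers of the $L^p$ norm of curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Maity proved that spherical and hyperbolic space forms are strict local minimizers of $\int|R|^p\,dv$ among unit-volume metrics when $p\ge\max(2,n/2)$. We prove that in every even dimension $n\ge6$ they are the global minimizers, and are unique up to diffeomorphism. The range $p\ge n/2$ is optimal. The proof determines the best constant in the pointwise bound for the Chern--Gauss--Bonnet integrand by $|R|^{n/2}$, together with all equality cases and a quadratic remainder.
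\end{abstract}
\maketitle

\section{Introduction}

Manifolds are closed and connected, and metrics are smooth. For a metric $g$ on $M^n$ put
\[
\mathcal R_p(g)=\int_M|R|^p\,dv_g,\qquad
\mathcal E_p(g)=\Vol(g)^{\frac{2p}n-1}\mathcal R_p(g),
\]
where $|R|^2=\sum R_{abcd}^2$. The functional $\mathcal E_p$ is scale invariant and equals $\mathcal R_p$ on metrics of unit volume.

\subsection*{Previous results}
Maity \cite[Theorem 1.1(i),(ii)]{M1} proved that spherical space forms are strictly stable for $\mathcal R_p$ when $p\ge2$, and that hyperbolic manifolds are strictly stable when $p\ge n/2$. She deduced that they are strict minimizers in a $C^{2,\alpha}$-neighbourhood. Related local results are due to Muto \cite{Mu} and Gursky--Viaclovsky \cite{GV} for quadratic functionals, and to Maity \cite{M2} for rank one symmetric spaces. The last paper singles out global minimization as a hard problem.

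Global results are known in low dimensions. For $n=2$ and $n=4$ they follow from the Gauss--Bonnet formula; in particular Einstein $4$-manifolds minimize $\mathcal R_2$ \cite[Chapter 4]{Be}. Besson, Courtois and Gallot \cite{BCG} proved that hyperbolic metrics locally minimize $\int|\mathrm{scal}|^{n/2}$. The global version of that statement is Schoen's conjecture, which would imply that they minimize $\mathcal R_{n/2}$. It holds for $n=3$ by Perelman's work and is open in higher dimensions (see \cite{Sch}).

For even $n\ge6$, the Chern--Gauss--Bonnet formula gives the classical bound $\mathcal R_{n/2}\ge c(n)|\chi(M)|$ for some $c(n)>0$. To my knowledge the best constant was not known in any of these dimensions, and neither the round sphere nor a hyperbolic metric was known to minimize $\mathcal R_{n/2}$ there.

\subsection*{New results}
Let $\omega_n$ be the volume of the unit sphere $S^n$.

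\begin{thm}\label{A}
Let $n\ge6$ be even and let $p\ge n/2$.
\begin{enumerate}
\item[(a)] Every Riemannian manifold $(M^n,g)$ satisfies
\begin{equation}\label{main}
\mathcal E_p(g)\ \ge\ \bigl(2n(n-1)\bigr)^{p/2}\Bigl(\frac{\omega_n}{2}\,|\chi(M)|\Bigr)^{2p/n}.
\end{equation}
Equality holds if and only if $g$ has constant sectional curvature.
\item[(b)] Let $g_0$ be a unit-volume metric of nonzero constant curvature on $M^n$. Then $\mathcal R_p(g)\ge\mathcal R_p(g_0)$ for \emph{every} unit-volume metric $g$ on $M$. Equality holds if and only if $g=\phi^*g_0$ for a diffeomorphism $\phi$.
\end{enumerate}
\end{thm}

No closeness, sign or pinching condition is imposed on $g$. Part (b) fails for every $p<n/2$, and it fails for odd-dimensional spheres (Section \ref{sharp}). The method does not apply to odd-dimensional hyperbolic manifolds, and we leave that case open.

Theorem \ref{A} rests on an algebraic inequality. Let $n=2k$, $V=\C^n$ and $N=\binom n2$. Give $\Lambda^2V$ the Hermitian product for which the vectors $e_a\wedge e_b$, $a<b$, are orthonormal. For $A\in\operatorname{End}(\Lambda^2V)$ define $\|A\|^2=\tr(A^*A)/N$ and
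\[
P(A)=\frac1{2^k\,n!}\sum_{\pi,\tau\in S_n}\operatorname{sgn}(\pi\tau)\prod_{i=1}^k
\bigl\langle e_{\pi(2i-1)}\wedge e_{\pi(2i)},\,A(e_{\tau(2i-1)}\wedge e_{\tau(2i)})\bigr\rangle .
\]
Thus $\|I\|=P(I)=1$. Let $\Rm$ be the curvature operator of $g$, normalized to be $I$ on the unit sphere. Then $|R|^2=2n(n-1)\|\Rm\|^2$, and the Chern--Gauss--Bonnet theorem \cite{Ch} reads
\begin{equation}\label{CGB}
\int_MP(\Rm)\,dv_g=\frac{\omega_n}2\,\chi(M).
\end{equation}
For non-orientable $M$ this follows by passing to the double cover. Put
\[
\mathcal C=\{c\,\Lambda^2U:\ c\ge0,\ U\in \mathrm U(n)\}.
\]

\begin{thm}\label{B}
Let $n=2k\ge6$. Every $A\in\operatorname{End}(\Lambda^2V)$ satisfies
\begin{equation}\label{pf}
|P(A)|\le\|A\|^k,
\end{equation}
with equality if and only if $A\in\mathcal C$. Moreover, there is $c_n>0$ such that
\begin{equation}\label{stab}
\|A\|^k-|P(A)|\ge c_n\|A\|^{k-2}\dist(A,\mathcal C)^2 .
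\end{equation}
\end{thm}

Integrating \eqref{stab} gives a stability estimate valid for all metrics:
\[
\int_M\|\Rm\|^k\,dv_g-\frac{\omega_n}2|\chi(M)|\ \ge\ c_n\int_M\|\Rm\|^{k-2}\dist(\Rm,\mathcal C)^2\,dv_g .
\]
Theorem \ref{B} assumes neither symmetry nor the Bianchi identity. By Chern--Weil theory it therefore also gives $\int\|F\|^{k}\ge\frac{\omega_n}2|e(E)[M]|$ for the curvature $F$ of any metric connection on an oriented rank $n$ bundle $E$ over an oriented $M^n$.

When $A$ is diagonal in the basis $e_a\wedge e_b$, \eqref{pf} reduces to a known Hadamard-type inequality for hafnians (Roos \cite{Ro}; see \cite{CLL} for permanents). For general real $A$ it would follow from a conjecture of C.~N.~Yang on norms of exterior products, described in \cite{Ya}.

We prove \eqref{pf} by induction on the dimension. A maximizer may be taken positive semidefinite. Its variational equations force its largest complex sectional curvature to be either exactly $1$ or less than $\sqrt2/3$. In the first case it is the identity. The second case is excluded by a separate estimate, Proposition \ref{op}.

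\section{The Pfaffian as an expectation}

Hermitian products are linear in the second variable. Identify $v\wedge w$ with $(v\otimes w-w\otimes v)/\sqrt2$, and extend operators on $\Lambda^2V$ by zero on symmetric tensors. For $A\in\operatorname{End}(\Lambda^2V)$, let $A_{ab}=A_{ba}$ denote $A$ acting on the factors $a,b$ of $V^{\otimes n}$. For $S\in\operatorname{End}V$, let $S_a$ denote $S$ acting on the factor $a$, and let $\hat S$ be the restriction of $S\otimes1+1\otimes S$ to $\Lambda^2V$. Put
\[
\psi=\frac1{\sqrt{n!}}\sum_{\pi\in S_n}\operatorname{sgn}(\pi)\,e_{\pi(1)}\otimes\dots\otimes e_{\pi(n)},\qquad \ev T=\langle\psi,T\psi\rangle .
\]
The unit vector $\psi$ lies in $(\Lambda^2V)^{\otimes k}$. Up to a phase it does not depend on the orthonormal basis. By the definition of $P$,
\begin{equation}\label{exp}
P(A)=\ev{A^{\otimes k}}=\ev{A_{12}A_{34}\cdots A_{n-1,n}}.
\end{equation}
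In particular $P$ is real on Hermitian operators and nonnegative on positive semidefinite ones. Also $P((\Lambda^2U)A)=\det U\cdot P(A)$ for unitary $U$.

Permuting the tensor factors multiplies $\psi$ by a sign. Hence \emph{$\ev T$ is unchanged when the factors are relabelled}. We use this repeatedly.

Let $\Ric(A)=2\tr_2A\in\operatorname{End}V$, where $\tr_2$ is the partial trace over the second factor. Then
\[
\langle v,\Ric(A)v\rangle=\sum_b\langle v\wedge e_b,A(v\wedge e_b)\rangle,\qquad \tr(\hat SA)=\tr(S\Ric(A)).
\]

\begin{lem}
For all $S\in\operatorname{End}V$ and $A\in\operatorname{End}(\Lambda^2V)$,
\begin{align}
\textstyle\sum_aS_a\psi&=(\tr S)\psi,\label{one}\\
\textstyle\sum_{b:\,b\ne a}A_{ab}\psi&=\Ric(A)_a\psi\quad\text{for each }a,\label{two}\\
\ev{A_{12}}&=\tr A/N.\label{three}
\end{align}
Let $E\subset V$ be a complex $2$-plane, let $\Pi$ be the orthogonal projection onto the line $\Lambda^2E$, and let $A'$ be the compression of $A$ to $\Lambda^2(E^\perp)$. Then
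\begin{equation}\label{four}
\ev{\Pi\otimes A^{\otimes(k-1)}}=P(A')/N,
\end{equation}
where $P(A')$ is computed in dimension $n-2$.
\end{lem}

\begin{proof}
Identity \eqref{one} is the derivative of $T^{\otimes n}\psi=(\det T)\psi$ at the identity.

Write $A=\sum_\mu S^\mu\otimes T^\mu$ on $V\otimes V$. By \eqref{one},
\[
\sum_{b:\,b\neq a}A_{ab}\psi=\sum_\mu\bigl((\tr T^\mu)S^\mu-S^\mu T^\mu\bigr)_a\psi
=\bigl(\tr_2A-\tr_2(A\Phi)\bigr)_a\psi,
\]
where $\Phi(v\otimes w)=w\otimes v$. Since $A\Phi=-A$, this is \eqref{two}.

Finally,
\begin{equation}\label{laplace}
\psi=N^{-1/2}\sum_{a<b}\pm(e_a\wedge e_b)\otimes\psi^{ab},
\end{equation}
where $\psi^{ab}$ is the analogue of $\psi$ for $\{e_a,e_b\}^\perp$. The $\psi^{ab}$ are orthonormal, which gives \eqref{three}. Choosing the basis so that $e_1,e_2$ span $E$ gives \eqref{four}.
\end{proof}

\section{A bound by operator norms}

The positivity argument in the next proof was suggested by the estimates of Bell \cite{Bell} and Christiansen \cite{Chr} for fermionic density matrices.

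\begin{prop}\label{op}
Suppose $0\le A\le\lambda I$ and $\Ric(A)\le D\,I$. Then
\[
(n-1)!!\,P(A)\le\Bigl(\frac{D+\lambda}2\Bigr)^k .
\]
\end{prop}

\begin{proof}
By continuity we may assume that $A$ is positive definite on $\Lambda^2V$. For $0\le j\le k$ put
\[
B_j=A_{12}A_{34}\cdots A_{2j-1,2j}\ge0,\qquad p_j=\ev{B_j}>0,\qquad m_j=n-2j .
\]
Here $B_0$ is the identity, so $p_0=1$, and $p_k=P(A)$. For $1\le j\le k-1$ put $q_j=\ev{B_jA_{2j,n}}$. Below, terms with coefficient zero are omitted.

Let $0\le j\le k-1$. Then $B_j$ commutes with $\Ric(A)_n$, so $\ev{B_j\Ric(A)_n}\le Dp_j$. Expand the left side by \eqref{two}. The term $\ev{B_jA_{bn}}$ equals $q_j$ if $b\le2j$, and equals $p_{j+1}$ if $2j<b<n$. Hence $q_j$ is real and
\begin{equation}\label{r1}
(m_j-1)p_{j+1}+2j\,q_j\le Dp_j .
\end{equation}

Now let $1\le j\le k$. Put $H=\sum_bA_{2j,b}$, where $b$ runs over the $m_j+1$ indices $2j-1,2j+1,2j+2,\dots,n$. This operator is Hermitian and commutes with $B_{j-1}\ge0$. By Cauchy--Schwarz,
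\[
\ev{B_{j-1}H}^2\le p_{j-1}\ev{B_{j-1}H^2}.
\]
Relabelling the factors gives $\ev{B_{j-1}H}=(m_j+1)p_j$ and
\[
\ev{B_{j-1}H^2}=(m_j+1)\bigl(\ev{B_{j-1}A_{2j-1,2j}^2}+m_jq_j\bigr)\le(m_j+1)(\lambda p_j+m_jq_j).
\]
Therefore
\begin{equation}\label{r2}
(m_j+1)\,p_j^2/p_{j-1}\le\lambda p_j+m_jq_j .
\end{equation}

Add $m_j$ times \eqref{r1} to $2j$ times \eqref{r2}. The terms in $q_j$ cancel. Dividing by $p_j$ and writing $r_j=p_j/p_{j-1}$, we get
\[
m_j(m_j-1)\,r_{j+1}+2j(m_j+1)\,r_j\le m_jD+2j\lambda\qquad(0\le j\le k).
\]
Sum over $j$. For $1\le j\le k$ the coefficient of $r_j$ is
\[
(m_j+2)(m_j+1)+2j(m_j+1)=2(k+1)(m_j+1).
\]
The right sides add up to $k(k+1)(D+\lambda)$. Thus
\[
\frac1k\sum_{j=1}^k(m_j+1)r_j\le\frac{D+\lambda}2 .
\]
The product of the $k$ positive numbers $(m_j+1)r_j$ is $(n-1)!!\,P(A)$. The arithmetic--geometric mean inequality finishes the proof.
\end{proof}

\section{The sharp inequality}

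We use the unitary normal form of a complex $2$-vector \cite{Yo}. In a Hermitian space of dimension $2l$, every $2$-vector can be written as $\sum_{i=1}^lb_i\,f_i\wedge f_i'$, with $b_i\ge0$ and $f_1,f_1',\dots,f_l,f_l'$ an orthonormal basis. For an operator $T$ we write $|T|^2=\tr T^*T$, without normalization.

\begin{prop}\label{ineq}
Inequality \eqref{pf} holds for all $k\ge2$. If $k\ge3$ and $|P(A)|=\|A\|=1$, then $A$ is unitary.
\end{prop}

\begin{proof}
For $k=2$, \eqref{laplace} gives $P(A)=\frac16\sum_{J,L}\pm A(J,L)\,A(J^c,L^c)$. Here the matrix entries of $A$ are indexed by two-element subsets of $\{1,2,3,4\}$. So \eqref{pf} follows from Cauchy--Schwarz.

Let $k\ge3$ and assume \eqref{pf} in dimension $n-2$. Put
\[
\Theta=\max\{|P(A)|:\|A\|=1\}\ge1 .
\]

\smallskip\noindent\emph{Step 1: reduction to $A\ge0$.}
Let $A$ be a maximizer, with polar decomposition $A=WA_+$, where $W$ is unitary and $A_+\ge0$. Write $A=(WA_+^{1/2})A_+^{1/2}$ in \eqref{exp} and apply Cauchy--Schwarz:
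\[
\Theta^2=|P(A)|^2\le P(WA_+W^*)\,P(A_+)\le\Theta\,P(A_+).
\]
So $A_+$ is also a maximizer. It therefore suffices to show that every positive semidefinite maximizer equals $I$. From now on $A\ge0$, $\tr A^2=N$ and $P(A)=\Theta$.

\smallskip\noindent\emph{Step 2: the variational equations.}
The operator $A$ maximizes $P$ on the unit sphere of Hermitian operators. By Lagrange multipliers,
\begin{equation}\label{EL}
\ev{X\otimes A^{\otimes(k-1)}}=\Theta\tr(XA)/N
\end{equation}
for Hermitian $X$, and hence by linearity for all $X$. For Hermitian $S\in\operatorname{End}V$, \eqref{one} and \eqref{EL} give
\[
\Theta\tr S=\bigl\langle(\textstyle\sum_aS_a)A^{\otimes k}\bigr\rangle=k\,\ev{(\hat SA)\otimes A^{\otimes(k-1)}}=k\,\Theta\tr(\hat SA^2)/N .
\]
Since $N=k(n-1)$, this says
\begin{equation}\label{bal}
\tr(\hat SA^2)=(n-1)\tr S .
\end{equation}

\smallskip\noindent\emph{Step 3: a plane of maximal curvature.}
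Let $K>0$ be the maximum of $\langle\sigma,A\sigma\rangle$ over unit decomposable $\sigma\in\Lambda^2V$. Choose the orthonormal basis so that it is attained at $\sigma=e_1\wedge e_2$. Let $E$ be the span of $e_1,e_2$ and let $F=E^\perp$. Decompose
\[
\Lambda^2V=L_0\oplus L_1\oplus L_2,\qquad L_0=\Lambda^2F,\quad L_1=E\wedge F,\quad L_2=\C\sigma .
\]
Every element of $L_1$ has the form $\varphi=u\wedge e_2+e_1\wedge v$ with $u,v\in F$, and $|\varphi|^2=|u|^2+|v|^2$. For real $t$ the vector
\[
\sigma_t=(e_1+tu)\wedge(e_2+tv)=\sigma+t\varphi+t^2u\wedge v
\]
satisfies $\langle\sigma_t,A\sigma_t\rangle\le K|\sigma_t|^2$, with equality at $t=0$. The terms of order $t$ show that $A\sigma\perp L_1$. So $A\sigma=K\sigma+\eta$ with $\eta\in L_0$, and $A$ has the block form
\[
A=\begin{pmatrix}A'&Y&\eta\\ Y^*&G&0\\ \eta^*&0&K\end{pmatrix}.
\]
The terms of order $t^2$ give $\langle\varphi,G\varphi\rangle+2\operatorname{Re}\langle\eta,u\wedge v\rangle\le K|\varphi|^2$. Multiplying $u$ and $v$ by a common phase, we obtain
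\begin{equation}\label{second}
\langle\varphi,G\varphi\rangle+2|\langle\eta,u\wedge v\rangle|\le K|\varphi|^2 .
\end{equation}
In particular $0\le G\le K\,I$.

Write $\eta=\sum_{i=1}^{k-1}b_if_i\wedge f_i'$ in normal form. For each $i$ consider the four pairs
\[
(u,v)=(f_i,\pm f_i')/\sqrt2,\qquad (u,v)=(f_i',\pm f_i)/\sqrt2 .
\]
The corresponding $4(k-1)$ vectors $\varphi$ form an orthonormal basis of $L_1$. By \eqref{second}, each satisfies $0\le\langle\varphi,G\varphi\rangle\le K-b_i$. Hence $b_i\le K$ and $|G|^2\le K\tr G\le4K\sum_i(K-b_i)$. Consequently
\begin{equation}\label{G}
|G|^2+2|\eta|^2\le2(n-2)K^2-2\sum_ib_i(2K-b_i)\le2(n-2)K^2 .
\end{equation}

\smallskip\noindent\emph{Step 4: the induction hypothesis.}
Put $x=|Y|^2$ and $y=K^2$. Let $S$ be the orthogonal projection onto $E$, so that $\hat S$ is multiplication by $i$ on $L_i$. Then \eqref{bal} and $\tr A^2=N$ read
\begin{align}
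2(n-1)&=x+|G|^2+2|\eta|^2+2y,\label{n1}\\
N&=|A'|^2+2x+|G|^2+2|\eta|^2+y.\label{n2}
\end{align}
From \eqref{n1} and \eqref{G},
\begin{equation}\label{xy}
y\le n-1,\qquad x\ge2(n-1)(1-y).
\end{equation}
Let $N'=\binom{n-2}2=N-(2n-3)=(k-1)(n-3)$. Subtracting \eqref{n1} from \eqref{n2} gives
\[
|A'|^2=N'+y-1-x .
\]
Take $X=\Pi$ in \eqref{EL} and use \eqref{four}. This gives $\Theta K=P(A')$. By the induction hypothesis,
\[
\Theta^2y\le\Bigl(1+\frac{y-1-x}{N'}\Bigr)^{k-1}\le\exp\Bigl(\frac{y-1-x}{n-3}\Bigr).
\]
Since $\Theta\ge1$, we conclude that
\begin{equation}\label{key}
\log y\le\frac{y-1-x}{n-3}.
\end{equation}

\smallskip\noindent\emph{Step 5: $K>1$ is impossible.}
The concave function $t\mapsto\log t-\frac{t-1}{n-3}$ vanishes at $t=1$. At $t=n-1$ it is at least $\log5-\frac43>0$, because $n\ge6$. So it is positive on $(1,n-1]$. As $x\ge0$ and $y\le n-1$, \eqref{key} forces $y\le1$.

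\smallskip\noindent\emph{Step 6: $K<1$ is impossible.}
Suppose $y<1$. By \eqref{xy} and \eqref{key},
\[
\log y\le-\frac{2n-1}{n-3}(1-y)<-2(1-y).
\]
The concave function $t\mapsto\log t+2(1-t)$ vanishes at $t=1$. It is positive at $t=\frac29$, since $\log\frac92<1.51<\frac{14}9$. It is therefore nonnegative on $[\frac29,1]$, and so $K^2<\frac29$.

By the definition of $K$ we have $\Ric(A)\le(n-1)K\,I$. A unit $2$-vector has a normal form $\xi=\sum_{i=1}^ka_i\sigma_i$, with $\sigma_i$ unit decomposable and $\sum a_i^2=1$. So
\[
|A^{1/2}\xi|\le\sqrt K\sum_i a_i\le\sqrt{kK},
\]
that is, $A\le kK\,I$. Concavity of the logarithm gives
\[
\log (n-1)!!=\sum_{j=1}^k\log(2j-1)\ge\frac12\int_0^{2k}\log t\,dt=k\log\frac{2k}e .
\]
Proposition \ref{op} now yields
\[
\Theta^{1/k}\le\frac e{2k}\cdot\frac{(3k-1)K}2<\frac{3e}4\cdot\frac{\sqrt2}3=\frac e{\sqrt8}<1 .
\]
This contradicts $\Theta\ge1$.

\smallskip\noindent\emph{Step 7: conclusion.}
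We have shown that $K=1$. Then \eqref{key} gives $Y=0$, and \eqref{n1} shows that equality holds throughout \eqref{G}. Hence $\eta=0$ and $|G|^2=2(n-2)=\dim L_1$. Since $0\le G\le I$, it follows that $G=I$. Thus $A$ is the identity on $L_1\oplus L_2=E\wedge V$.

This conclusion holds for every plane $E$ at which $K$ is attained. For each unit $f\in F$, the plane spanned by $e_1$ and $f$ is now such a plane. So $A$ is also the identity on $f\wedge V$ for every $f\in F$. Therefore $A=I$ and $\Theta=1$.
\end{proof}

\section{Equality and stability in Theorem \ref{B}}

\subsection*{Equality}
Elements of $\mathcal C$ give equality, because $P(\Lambda^2U)=\det U$. Conversely, suppose $|P(A)|=\|A\|=1$. By Proposition \ref{ineq}, $A$ is unitary. So by \eqref{exp}, $A^{\otimes k}\psi$ is a unimodular multiple of $\psi$. Now $\langle\psi,\xi^{\otimes k}\rangle$ is a fixed nonzero multiple of the exterior power $\xi^k\in\Lambda^nV\cong\C$. Hence $A$ preserves the polynomial $\xi\mapsto\xi^k$ up to a unimodular factor. Such linear preservers are classical (compare \cite{MW}), and we include the short argument.

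A $2$-vector $\xi$ is decomposable if and only if $\xi\wedge\xi=0$. This holds if and only if $\xi^2\wedge\zeta_1\wedge\dots\wedge\zeta_{k-2}=0$ for all $2$-vectors $\zeta_i$. By polarization, $A$ preserves this condition.

A family of planes that pairwise intersect nontrivially either has a common line or lies in a $3$-space. So an $(n-1)$-dimensional linear space of decomposable $2$-vectors has the form $u\wedge V$. Thus $A(e_i\wedge V)=u_i\wedge V$ for pairwise non-proportional unit vectors $u_i$.

For $i\neq j$, the orthogonal complements of $\C\,e_i\wedge e_j$ in $e_i\wedge V$ and in $e_j\wedge V$ are orthogonal to each other. Since $A$ is unitary, the same holds with $u_i,u_j$ in place of $e_i,e_j$. Taking a unit vector $w\perp u_i,u_j$, we get $\langle u_i,u_j\rangle=\langle u_i\wedge w,u_j\wedge w\rangle=0$.

After composing with some $\Lambda^2U$, we may therefore assume that $A(e_i\wedge e_j)=c_{ij}\,e_i\wedge e_j$ with $c_{ij}=c_{ji}$ and $|c_{ij}|=1$. The product of the $c_{ij}$ over a perfect matching does not depend on the matching. Hence $c_{ij}c_{lm}=c_{il}c_{jm}$ for distinct indices. It follows that $c_{1i}c_{1j}/c_{ij}$ has the same value $d_1^2$ for all distinct $i,j\ge2$. With $d_i=c_{1i}/d_1$ we get $c_{ij}=d_id_j$ for all $i\ne j$. So $A\in\mathcal C$.

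\subsection*{Stability}
On the unit sphere, the function $1-|P|$ is nonnegative and vanishes exactly on the compact submanifold $\mathcal O=\{\Lambda^2U:U\in\mathrm U(n)\}$. It is smooth near $\mathcal O$ and invariant under left multiplication by $\mathcal O$. By compactness and homogeneity, \eqref{stab} follows once its Hessian at $I$ is positive on the normal space of $\mathcal O$ in the sphere.

The tangent space of $\mathcal O$ at $I$ is $\{i\hat S:S=S^*\}$. So a normal vector is an orthogonal sum $X=\hat S+W$, where $S$ is Hermitian, $\tr S=0$ and $\Ric(W)=0$. Put $Q(X,Z)=\ev{X_{12}Z_{34}}$. By \eqref{one} and \eqref{three},
\[
(k-1)\,Q(\hat S,Z)=-\tr(\hat SZ)/N\qquad\text{for all }Z.
\]
Applying \eqref{two} to $W$, first with $a=2$ and then with $a=3$, gives
\[
\tr(W^2)/N+(n-2)\ev{W_{12}W_{23}}=0,\qquad 2\ev{W_{12}W_{23}}+(n-3)Q(W,W)=0 .
\]
Hence $(k-1)Q(W,W)=\tr(W^2)/(N(n-3))$. Since $\tr X=0$,
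\[
P(I+tX)=1+\frac k2\,t^2\Bigl(\frac{\tr W^2}{N(n-3)}-\|\hat S\|^2\Bigr)+O(t^3).
\]
Also $\|I+tX\|^2=1+t^2(\|\hat S\|^2+\|W\|^2)$. Therefore
\[
1-\frac{|P(I+tX)|}{\|I+tX\|^k}\ge\frac k2\,t^2\Bigl(2\|\hat S\|^2+\frac{n-4}{n-3}\|W\|^2\Bigr)+O(t^3).
\]
This completes the proof of Theorem \ref{B}.\qed

\section{Proof of Theorem \ref{A}}

The cone $\mathcal C$ contains curvature operators that are not multiples of $I$, such as $\Lambda^2U$ for a reflection $U$. So rigidity requires a global argument.

\begin{prop}\label{rigid}
Let $(M^n,g)$ be closed and connected, with $n\ge6$. If $\Rm\in\mathcal C$ at every point, then $g$ has constant sectional curvature.
\end{prop}

\begin{proof}
Assume that $g$ is not flat, and let $\Omega$ be a component of $\{\Rm\ne0\}$.

\smallskip\noindent\emph{Algebraic form.}
The homomorphism $\Lambda^2$ on $\mathrm{GL}_n(\C)$ has kernel $\{\pm1\}$ and closed image. So, locally on $\Omega$, we can write $\Rm=\Lambda^2S$, where $S$ is smooth and is a positive multiple of a unitary map at each point. Since $\Rm$ is real and symmetric, $\bar S=\pm S$ and $S^T=\pm S$. Thus
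\[
\Rm=\varepsilon\Lambda^2B,\qquad\varepsilon=\pm1,\quad B\text{ real},\quad B^T=\pm B,\quad B^TB=\mu^2I,
\]
where $\mu=\|\Rm\|^{1/2}$. If $B$ were skew, the first Bianchi identity would give $\beta\wedge\beta=0$ for the associated nondegenerate $2$-form $\beta$, which is impossible. So $B$ is symmetric.

Let $E_\pm$ be the eigenbundles of $B$ for the eigenvalues $\pm\mu$. Replacing $B$ by $-B$ if necessary, assume $\dim E_+\ge\dim E_-$. These dimensions and $\varepsilon$ are constant on $\Omega$.

\smallskip\noindent\emph{$B$ is a Codazzi tensor.}
This observation goes back to Thomas \cite{Th}. In a local orthonormal frame $(e_a)$, the forms $\theta^a=\langle B\,\cdot,e_a\rangle$ are a coframe, and the curvature forms are $\varepsilon\,\theta^a\wedge\theta^b$. Let the $2$-forms $T^a$ be the components of $d^\nabla B$. The second Bianchi identity says
\[
T^a\wedge\theta^b=T^b\wedge\theta^a .
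\]
So $T^a\wedge\theta^a\wedge\theta^b=0$ for all $b$. Hence $T^a\wedge\theta^a=0$, and $T^a=\alpha^a\wedge\theta^a$ with $\alpha^a=\sum_{c\ne a}\alpha^a_c\theta^c$. The identity becomes $\alpha^a_c=-\alpha^b_c$ for distinct $a,b,c$. Using three indices different from $c$ gives $\alpha^a_c=0$.

Thus $C(X,Y,Z)=\langle(\nabla_XB)Y,Z\rangle$ is totally symmetric. Differentiating the eigenvector equations gives, for all $X$ and for local sections $Y,Z$,
\begin{align}
C(X,Y,Z)&=\pm X(\mu)\langle Y,Z\rangle&&(Y,Z\in E_\pm),\label{c1}\\
C(X,Y,Z)&=-2\mu\langle\nabla_XY,Z\rangle&&(Y\in E_-,\ Z\in E_+).\label{c2}
\end{align}
If $X,Y$ are orthonormal vectors in the same eigenbundle, then $\pm X(\mu)=C(X,Y,Y)=C(Y,X,Y)=0$. So $d\mu$ vanishes on each eigenbundle of rank at least $2$.

\smallskip\noindent\emph{Case $E_-=0$.}
Here $\mu$ is a positive constant on $\Omega$. So $\Omega$ is closed, $\Omega=M$, and $\Rm=\varepsilon\mu^2I$, as claimed.

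\smallskip\noindent\emph{Case $\dim E_-\ge2$.}
Again $\mu$ is constant. Among any three eigenvectors, two lie in the same eigenbundle, so \eqref{c1} and symmetry give $C=0$. Then $E_\pm$ are parallel, and mixed planes have curvature $0$. But their curvature is $-\varepsilon\mu^2\ne0$. So this case does not occur.

\smallskip\noindent\emph{Case $\dim E_-=1$.}
Let $\nu$ be a local unit section of $E_-$. Put $f=\mu^{-1/2}$, and write a prime for the derivative along $\nu$. Since $d\mu$ vanishes on $E_+$, we have $\nabla f=f'\nu$. By \eqref{c1}, \eqref{c2} and the symmetry of $C$,
\[
\nabla_\nu\nu=0,\qquad\nabla_X\nu=-\frac{\mu'}{2\mu}X=\frac{f'}fX\quad(X\in E_+).
\]
By the Riccati equation, mixed planes have curvature $-f''/f$. This curvature also equals $-\varepsilon\mu^2=-\varepsilon f^{-4}$. Hence
\begin{equation}\label{ode}
\nabla^2f(\nu,\nu)=f''=\varepsilon f^{-3}.
\end{equation}
For $X\in E_+$ we have $X(f')=\nabla^2f(X,\nu)=\langle\nabla_\nu(f'\nu),X\rangle=0$. Together with \eqref{ode}, this shows that $|\nabla f|^2+\varepsilon f^{-2}$ is constant on $\Omega$. Since $f^{-2}=\mu$ is bounded, $|\nabla f|$ is bounded on $\Omega$.

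If $\Omega\neq M$, there is a path of finite length in $\Omega$ tending to a point where $\Rm=0$. Along it $f\to\infty$, contradicting the gradient bound. So $\Omega=M$. Now \eqref{ode} fails at a maximum of $f$ if $\varepsilon=1$, and at a minimum if $\varepsilon=-1$. So this case does not occur either.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By \eqref{CGB}, Theorem \ref{B} and H\"older's inequality,
\[
\frac{\omega_n}2|\chi(M)|\le\int_M|P(\Rm)|\le\int_M\|\Rm\|^k\le\Vol(g)^{1-\frac kp}\Bigl(\int_M\|\Rm\|^p\Bigr)^{\frac kp}.
\]
Raising to the power $p/k$ gives \eqref{main}. If $g$ has constant curvature, every step is an equality. Conversely, equality forces $|P(\Rm)|=\|\Rm\|^k$ everywhere. Then $\Rm\in\mathcal C$ everywhere, and Proposition \ref{rigid} applies. This proves (a).

In (b), $g_0$ attains the bound \eqref{main}, so it is a global minimizer. Any other unit-volume minimizer $g$ has constant curvature. By \eqref{CGB}, the curvatures of $g$ and $g_0$ have the same absolute value. They also have the same sign, which is determined by whether $\pi_1(M)$ is finite. In the positive case, since $n$ is even, both metrics are round spheres or both are round projective spaces, so they are isometric. In the negative case they are isometric by Mostow rigidity. The converse is clear.
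\end{proof}

\section{Sharpness of the hypotheses}\label{sharp}

\subsection*{The exponent}
If $0<p<n/2$, then $\inf\mathcal E_p=0$ on every $M^n$. This observation is attributed to Gromov in \cite{M1}. To see it, embed a torus $T^{n-1}$ in a ball of $M$, and choose a metric that is a flat product on a collar of it. Lengthening the collar leaves $\mathcal R_p$ fixed and sends the volume to infinity.

\subsection*{Odd dimensions}
On an odd-dimensional sphere, the Berger metrics collapse with bounded curvature. So $\inf\mathcal E_p=0$ for every $p>0$. The proof of inequality \eqref{main} also covers the classical case $n=4$. We thus have a complete answer for spheres: \emph{for $n\ge3$ and $p>0$, the round metric on $S^n$ minimizes $\mathcal E_p$ if and only if $n$ is even and $p\ge n/2$.}

\subsection*{Products}
Theorem \ref{A}(b) does not extend to products of spheres. Let $g_1,g_2$ be unit round metrics on the factors of $S^m\times S^m$, so that $n=2m$. Let $f$ be a first spherical harmonic on the first factor, normalized so that $f^2$ has mean $1$. Then $\nabla^2f=-fg_1$, and $|\nabla f|^2$ has mean $m$. Put $w=1+tf$ and $g(t)=g_1+w^2g_2$. The warped product formulas give $dv_{g(t)}=w^m\,dv_{g(0)}$ and
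\begin{align*}
\frac{|R|^2}{4m(m-1)}&=\frac12+\frac{|\nabla^2w|^2}{(m-1)w^2}+\frac{(1-|\nabla w|^2)^2}{2w^4}\\
&=1-2tf+t^2\Bigl(\bigl(5+\tfrac m{m-1}\bigr)f^2-|\nabla f|^2\Bigr)+O(t^3).
\end{align*}
It follows that
\[
\frac{\mathcal E_p(g(t))}{\mathcal E_p(g(0))}=1+\frac p2\Bigl(p-2m+3+\frac1{m-1}\Bigr)t^2+O(t^3).
\]
So the product metric is not even a local minimizer when $p<n-3-\frac1{m-1}$. This includes $p=n/2$ for all $m\ge4$. It also shows that the range $p\in[2,n]$, stated for products of spherical space forms in \cite[Theorem 1.1(iii)]{M1}, must be restricted. None of our proofs uses results from \cite{M1}.

\end{document}
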